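\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\newtheorem{crli}[thmi]{Corollary}
\renewcommand{\thethmi}{\Alph{thmi}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bn}{\mathbf{N}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\fp}{\mathbf{F}_p}
\newcommand{\fpb}{\overline{\mathbf{F}}_p}
\newcommand{\ul}{\mathfrak{u}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ent}{\mathsf{H}}
\newcommand{\heb}{\mathrm{h}}
\newcommand{\dom}{\operatorname{Dom}}

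\begin{document}

\title{Random graphs, minimal ultraproducts and sofic entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ultraproducts of the sofic approximations of a non-abelian free group, ordered by weak containment. We show that this order has no least element and that it has continuum many minimal elements. In particular, there is a free profinite action which does not weakly contain the ultraproduct of random finite actions.

We also treat unlabelled graphs. For every large $d$ we give a local equation which can be solved at almost all the vertices of a random $d$-regular graph, while on certain $d$-regular graphs of arbitrarily large girth it always fails at a positive proportion of the vertices. So typical processes need not be universal, which answers a question of Backhausz and Szegedy for large $d$. The examples come from the supersingular locus of a unitary Shimura threefold.

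As a consequence, the sofic entropies of a free group have no smallest domain of definition.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a non-abelian countable free group and let $\ul$ be a non-principal ultrafilter on $\bn$. A \textit{sofic approximation} of $G$ is a sequence $\Sigma=(a_n)_n$ of actions on finite sets in which the proportion of fixed points of every $g\neq 1$ tends to $0$. Its ultraproduct $a^\Sigma_\ul$ is a free probability measure preserving (pmp) action. Following Kechris \cite{Ke}, we say that an action $a$ is \textit{weakly contained} in $b$, and write $a\prec b$, if the statistics of every finite partition in $a$ can be approximated in $b$. Thus $a^\Sigma_\ul\prec a^{\Sigma'}_\ul$ means that every colouring of the Schreier graphs of $\Sigma$ can be imitated on those of $\Sigma'$.

Ab\'ert and Elek \cite{AE} proved that the weak equivalence classes form a compact space, and Carderi \cite{Ca} described its limits as ultraproducts. The classes of the actions $a^\Sigma_\ul$ have a greatest element, because finite actions of $G$ are weakly dense \cite{Ke2}. This paper is about the other end of the order. Among all free actions there is a least one, the Bernoulli shift, by a theorem of Ab\'ert and Weiss \cite{AW}. Is there a least sofic approximation, carrying only the colourings that no approximation can avoid?

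The obvious candidate is the \textit{random approximation} $\Sigma_{\rm rand}$, whose $n$-th term sends the generators to independent uniform permutations of $\{1,\ldots,n\}$, independently for different $n$. It is easy to add structure to a random graph, for instance by planting a colouring. The difficulty is to remove some. We will show that this can be done, but only at the price of creating other structure.

\begin{thmi}\label{thma}
There is a chain $(H_n)_n$ of finite index subgroups of $G$, with free profinite action $a^{(H_n)}$, such that almost surely the following holds. No ultraproduct of finite actions with sizes tending to infinity is weakly contained in both $a^{(H_n)}$ and $a^{\Sigma_{\rm rand}}_\ul$.

In particular $a^{\Sigma_{\rm rand}}_\ul\not\prec a^{(H_n)}$, and $G$ has no least sofic approximation.
\end{thmi}

By compactness there are minimal approximations. There are in fact as many as possible.

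\begin{thmi}\label{thmb}
There is a continuum of sofic approximations $\{\Sigma_S\}_{S\subset\bn}$ of $G$ such that no ultraproduct of finite actions with sizes tending to infinity is weakly contained in two of the actions $a_\ul^{\Sigma_S}$. Consequently, the set of classes of ultraproducts of sofic approximations of $G$ has continuum many minimal elements.
\end{thmi}

Carderi asked in \cite[\S3.1]{Ca} whether the Bernoulli shift of a non-amenable group can arise as the ultraproduct of a sofic approximation. Such an approximation would be a least one, so Theorem \ref{thma} excludes this for free groups, even up to weak equivalence.

\subsection*{Regular graphs}

For graphs without labels the corresponding theory is the local-global convergence of Hatami, Lov\'asz and Szegedy \cite{HLS}. We use the terminology of Backhausz and Szegedy \cite{BS}. A \textit{large girth sequence} is a sequence of finite $d$-regular graphs which converges locally to the $d$-regular tree. It \textit{models} an invariant finite-valued process on the tree if the process is a local limit of colourings of these graphs. A process is \textit{universal} if every large girth sequence models it. It is \textit{typical} if, along some fixed sequence of sizes, independent random $d$-regular graphs model it almost surely.

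Universal processes are typical, and the second part of \cite[Question 1]{BS} asks about the converse. Gamarnik and Sudan \cite{GS} and Rahman and Vir\'ag \cite{RV} found, for large $d$, typical processes which are not limits of factors of i.i.d. Their results limit local algorithms, but do not give any large girth graphs from which these processes are absent.

For a function $x$ on the vertices of a graph, put $\Delta x(v):=\sum_{w\sim v}(x(v)-x(w))$.

\begin{thmi}\label{thmc}
For every sufficiently large $d$ there are a prime $p$ and $\eps>0$ with the following properties.
\begin{enumerate}[(1)]
\item With probability tending to $1$, the random $d$-regular graph on $n$ vertices has an $\fp$-valued function $x$ with $\Delta x=1$ at all but $o(n)$ vertices.
\item There are $d$-regular graphs of arbitrarily large girth on which every $\fp$-valued function $x$ has $\Delta x\neq1$ at a proportion at least $\eps$ of the vertices.
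\end{enumerate}
Hence some typical process is not universal. Moreover, every locally-globally convergent large girth sequence models a process which is not universal.
\end{thmi}

Our method does not cover small degrees. It is specific to linear equations and says nothing, for example, about the independence ratio.

The proofs rest on an alternative from linear algebra. On a finite set, either a homogeneous system has exponentially many solutions, or the transposed system is almost solvable for every right hand side. Each case produces a colouring. On random graphs the first kind of colouring is excluded by a first moment computation, in the tradition of \cite{BoF,BS,Me}. The main point is to exclude the second kind on graphs of large girth.

For this we evaluate modular forms in characteristic $p$ at the superspecial points of a tower of Shimura threefolds, whose supersingular locus was described by Vollaard and Wedhorn \cite{VW}. Building codes from supersingular points in a modular tower is the idea of Tsfasman, Vl\u adu\c t and Zink \cite{TVZ}; see \cite{CLP,Ma} for varieties of higher dimension. Here the supersingular curves turn the code into a Tanner code \cite{Ta} on a graph of large girth. The obstruction then comes from multiplying two forms, as in the error locating arguments of coding theory \cite{Pe}.

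\subsection*{Sofic entropy}

Bowen's entropy $\heb_\Sigma$ \cite{Bo} is non-negative only on a certain class of actions, its \textit{domain of definition} $\dom(\Sigma)$. Carderi \cite{Ca} identified this class with the actions weakly contained in $a^\Sigma_\ul$. Using \cite{AE2}, he deduced that a free group has continuum many incomparable domains. Our results describe the bottom of the family of all domains.

\begin{crli}\label{crld}
Almost surely, there is an action with non-negative entropy along $\Sigma_{\rm rand}$ and entropy $-\infty$ along the chain of Theorem \ref{thma}. Ordered by inclusion, the domains $\dom(\Sigma)$ have no least element and have continuum many minimal elements.
\end{crli}

\section{Codes on the supersingular locus}

This section contains all the algebraic geometry of the paper. Afterwards we will only use Theorem \ref{thm:tower} and Corollary \ref{crl:obstr}.

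\subsection{Towers of codes}

Let $\cg_0\leftarrow\cg_1\leftarrow\cdots$ be a tower of coverings of finite bipartite graphs, with $\cg_0$ connected. We call the vertices on one side \textit{points} and those on the other side \textit{curves}. We denote by $\cp_m$ the set of points of $\cg_m$ and by $D_m$ the degree of $\cg_m\to\cg_0$.

\begin{dfn}
Suppose that for every curve $C$ of $\cg_0$ we have a vector space $R_C$ of $\fpb$-valued functions on the neighbours of $C$. The \textbf{code} $T_m$ is the space of functions $s:\cp_m\to\fpb$ whose restriction to the neighbours of each lift of each $C$ belongs to $R_C$.
\end{dfn}

\begin{thm}\label{thm:tower}
There is an integer $c\geq1$ with the following property. Let $p\equiv3\pmod 4$ be a sufficiently large prime and put $t:=p^3+1$ and $\kappa:=c(p^2-1)$. Then there are a tower of simple $t$-regular graphs as above with girth tending to infinity, spaces $R_C$, and vector spaces $A_m$ of $\fpb$-valued functions on $\cp_m$ such that
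\begin{enumerate}[(1)]
\item a non-zero element of $R_C$ has at most $\kappa$ zeros,
\item if $g,h\in A_m$, then $gh\in T_m$,
\item for every $P\in\cp_0$, every function on the fibre of $\cp_m$ over $P$ is the restriction of an element of $A_m$.
\end{enumerate}
\end{thm}

What matters is that $\kappa$ is much smaller than $t$, so that $T_m$ is defined by far more equations than unknowns.

\subsection{The Shimura variety}

Let $B$ be the central division algebra of degree $4$ over $\bq(i)$ with invariants $\pm1/4$ at the two places above $5$ and $0$ elsewhere. It has a positive involution of the second kind. By real approximation, the $B$-module $B$ has a skew-hermitian form whose unitary group has signature $(1,3)$. Fix a lattice, and let $M_m$, $m\geq1$, be the associated moduli space of abelian varieties with principal level $3^m$. We use the following two groups of results.

\medskip\noindent
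\textit{Integral models} (\cite[\S5]{Ko}, \cite{La}). There is an integer $N_0$ such that the $M_m$ are smooth of relative dimension $3$ over $\bz[i][1/N_0]$, with finite \'etale transition maps. They are projective because $B$ is a division algebra. Their complex fibres are unions of compact ball quotients, so the canonical bundle $\ck$ is ample in characteristic $0$.

Therefore there is $k_1$ such that $\ck^{k_1}$ is very ample on the fibre of $M_1$ at every large prime $p$. We fix a large prime $p\equiv 3\pmod 4$ and put $X_m:=M_m\otimes\fpb$.

\medskip\noindent
\textit{The supersingular locus} (\cite[Theorem 6.30]{RZ}, \cite[Theorem B and Example G]{VW}). Let $\cn_n$ be the Rapoport--Zink space of supersingular unitary $p$-divisible groups of signature $(1,n-1)$, and let $J_n$ be the group of quasi-isogenies which acts on it. The completion of $X_m$ along its supersingular locus is a finite union of quotients of $\cn_4$ by discrete congruence subgroups of $J_4$, compatibly with the change of level.

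The irreducible components of $(\cn_4)_{\rm red}$ are Fermat curves of degree $p+1$, and $J_4$ permutes them transitively. Each curve contains $t$ superspecial points and each superspecial point lies on $t$ curves. In every connected component, the incidence graph of points and curves is the Bruhat--Tits tree of $J_4$.

\begin{lem}\label{lem:degree}
The canonical bundle of $\cn_4$ has degree at most $4(p^2-1)$ on each of these curves.
\end{lem}
\begin{proof}
The Hodge bundle of $\cn_n$ is the sum of a line bundle $\omega'$ and a bundle $\omega''$ of rank $n-1$. By Grothendieck--Messing theory the cotangent bundle is $\omega'\otimes\omega''$.

For $n=3$ we can compute on a Picard modular surface of high level, using the following facts from \cite[\S\S1--2]{dSG}. The bundles $\omega'$ and $\det\omega''$ have the same degree $\ell$ on a supersingular Fermat curve $Z$. The reduced supersingular locus is the divisor of a section of $(\omega')^{p^2-1}$. At each of its $p^3+1$ superspecial points, $Z$ meets $p$ other components transversally. This and the adjunction formula give
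\[(p^2-1)\ell=Z\cdot Z+p(p^3+1),\qquad Z\cdot Z+3\ell=p^2-p-2,\]
so $\ell=p^2-1$.

Taking the product with a constant $p$-divisible group of signature $(0,1)$ gives a morphism $Z\to\cn_4$. It pulls $\omega'$ back to $\omega'$ and $\omega''$ back to $\omega''\oplus\mathcal O$. So the pull-back of the canonical bundle $(\omega')^3\otimes\det\omega''$ has degree $4\ell$. In particular the morphism is not constant, and its image is a component on which the degree is at most $4\ell$. The transitivity of $J_4$ gives the same bound for all the components.
\end{proof}

\begin{lem}\label{lem:gen}
Put $j:=3k_1+2$. For every $m$, the restriction of $H^0(X_m,\ck^j)$ to any closed fibre of $\pi:X_m\to X_1$ is surjective.
\end{lem}
\begin{proof}
The variety $X_m$ lifts to the Witt vectors and has dimension $3\leq p$. So Kodaira vanishing holds on it \cite[Corollaire 2.8]{DI}, and $H^i(X_m,\ck^l)=0$ for $i\geq1$ and $l\geq2$. Hence $H^i(X_1,\pi_*\ck^{j}\otimes\ck^{-ik_1})=0$ for $i=1,2,3$. This says that $\pi_*\ck^j$ is $0$-regular with respect to the very ample bundle $\ck^{k_1}$. Therefore it is generated by its global sections \cite[Lecture 14]{Mu}.
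\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Consider the incidence graphs of superspecial points and supersingular curves of the $X_m$. The congruence groups which stabilize a connected component of $\cn_4$ act properly and cocompactly on its tree. As the level increases they form a normal chain with trivial intersection. So from some level $m_0$ on they act freely, the incidence graphs are simple and $t$-regular, and their girth tends to infinity. For $m_0$ large, the transition maps above $X_{m_0}$ induce coverings of these graphs and send each curve isomorphically onto its image.

Let $\cg_0$ be a connected component of the graph of $X_{m_0}$ and let $\cg_m$ be its preimage in the graph of $X_{m_0+m}$. Trivialize $\ck$ at the points of $\cp_0$ and, by pull-back, at those of $\cp_m$. Let $R_C$ be the space of functions obtained by evaluating $H^0(C,\ck^{2j})$, and let $A_m$ be the one obtained by evaluating $H^0(X_{m_0+m},\ck^j)$.

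Lemma \ref{lem:degree} gives (1) with $c=8j$, which does not depend on $p$. Property (2) is clear, and (3) follows from Lemma \ref{lem:gen}.
\end{proof}

\subsection{The obstruction}

\begin{crl}\label{crl:obstr}
Let $F\subset\cp_m$ be the fibre over a point of $\cp_0$. Suppose that a set $E\subset\cp_m$ and scalars $\lambda_Q$ satisfy
\[\sum_{Q\in F}s(Q)=\sum_{Q\in E}\lambda_Qs(Q)\quad\text{for every }s\in T_m.\]
Then $|E|\geq D_m$.
\end{crl}
\begin{proof}
Let $g\in A_m$ vanish on $E$. Taking $s=gh$ we get $\sum_{Q\in F}g(Q)h(Q)=0$ for every $h\in A_m$, so $g$ vanishes on $F$ by (3). Hence the surjection $A_m\to\fpb^F$ factors through a subspace of $\fpb^E$.
\end{proof}

\section{Ultraproducts of finite actions}

In this section we prove Theorems \ref{thma} and \ref{thmb}. We fix a prime as in Theorem \ref{thm:tower} with $t/2-2\geq3(\kappa+2)$, and a finite field $k$ over which all the $R_C$ are defined. We also fix a free basis of $G$ and two of its elements $\alpha,\beta$.

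\subsection{Two linear systems}

Choose a spanning tree of $\cg_0$ and use it to identify all the fibres of $\cg_m\to\cg_0$ with one set $W_m$. The lifts of an edge $e=(C,P)$ outside the tree join $(C,w)$ to $(P,\sigma_ew)$, for a permutation $\sigma_e$ of $W_m$. So the free group $\Gamma$ on the letters $\sigma_e$ acts on the sets $W_m$, and the maps $W_{m+1}\to W_m$ are equivariant. Since the girth tends to infinity, each non-trivial element of $\Gamma$ has no fixed point in $W_m$ for large $m$.

Delete from $\cg_0$ the spanning tree and two more edges, which we call the \textit{spare} edges. The number of remaining edges is at least $t/2-2$ times the number of vertices. So they contain a non-empty subgraph $\cg'$ of minimum degree at least $3(\kappa+2)$.

We can divide the edges of $\cg'$ into three classes, each with at least $\kappa+2$ edges at every vertex. Indeed, split each vertex into vertices of degree $3$ and at most one of smaller degree, and apply K\H onig's edge colouring theorem. Number the edges of $\cg'$ by $1,\ldots,q$ so that the classes are consecutive intervals $I_1<I_2<I_3$.

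Let $E_1$ be the direct sum of the $k$-forms of the $R_C$, for $C$ in $\cg'$, and let $E_2$ be the space of $k$-valued functions on the points of $\cg'$. An edge $e=(C,P)$ defines linear forms $\ph_e(f):=f_C(P)$ on $E_1$ and $\psi_e(z):=z(P)$ on $E_2$. By Theorem \ref{thm:tower}(1) we have the following property.

\medskip
\noindent$(*)$ \textit{If $I$ is one of the three classes with at most one edge removed, then the forms $(\ph_e)_{e\in I}$ separate the vectors of $E_1$ and the forms $(\psi_e)_{e\in I}$ separate those of $E_2$.}
\medskip

For $N\geq1$ and $1\leq e\leq q$, put $s_{N,e}:=\alpha^{-Ne}\beta\alpha^{Ne}$. Given an action of $G$ on $X$, consider the homogeneous system
\begin{equation}\tag{$\mathrm H_N$}
\psi_e(z(s_{N,e}x))-\ph_e(f(x))=0\qquad(1\leq e\leq q)
\end{equation}
for functions $(f,z):X\to E_1\times E_2$, and the inhomogeneous system
\begin{equation}\tag{$\mathrm I_N$}
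-\sum_ey_e(x)\ph_e=0,\qquad\sum_ey_e(s_{N,e}^{-1}x)\psi_e=\psi_1
\end{equation}
for functions $y:X\to k^q$. When $X$ is finite, the left hand sides of the two systems are transposed operators.

\begin{dfn}
A function is \textbf{$\eta$-constant} if it takes some value with probability greater than $1-\eta$. An \textbf{$\eps$-solution} of a system is a measurable function which satisfies it outside a set of measure at most $\eps$. A pmp action is
\begin{itemize}
\item \textbf{$N$-solvable} if $(\mathrm I_N)$ has an $\eps$-solution for every $\eps>0$,
\item \textbf{$N$-singular} if there is $\eta>0$ such that, for every $\eps>0$, the system $(\mathrm H_N)$ has an $\eps$-solution which is not $\eta$-constant.
\end{itemize}
\end{dfn}

These conditions only involve the joint distribution of finitely many translates of a finite partition. So if $a\prec b$ and $a$ has one of the two properties, then $b$ has it too.

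\begin{prop}\label{prop:alt}
An ultraproduct of actions on finite sets $X_n$ with $\lim_\ul|X_n|=\infty$ is $N$-solvable or $N$-singular.
\end{prop}
\begin{proof}
Let $r_n$ be the dimension of the space of solutions of $(\mathrm H_N)$ on $X_n$, and put $\delta:=\lim_\ul r_n/|X_n|$. The image of the transposed operator has codimension $r_n$, so every vector can be moved into it by changing at most $r_n$ coordinates. If $\delta=0$, the ultraproduct is therefore $N$-solvable.

If $\delta>0$, choose $\eta$ so small that there are fewer than $|k|^{\delta|X_n|/2}$ functions $X_n\to E_1\times E_2$ which are $2\eta$-constant, for $|X_n|$ large. Then for $\ul$-almost every $n$ some exact solution is not $2\eta$-constant. The ultraproduct of these solutions is not $\eta$-constant.
\end{proof}

\begin{crl}\label{crl:incomp}
Suppose that $a$ is not $N$-solvable and $b$ is not $N$-singular. Then no ultraproduct of finite actions with sizes tending to infinity is weakly contained in both.
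\end{crl}

\subsection{Random actions are not singular}

For Theorem \ref{thmb} we must allow a part of $\beta$ to be prescribed. We write $\ent$ for Shannon entropy.

\begin{prop}\label{prop:random}
For every $N\geq1$ and $\eta>0$ there are $\eps,\theta>0$ such that the following holds for $n$ large. Let $\alpha$ be a permutation of a set $X$ of size $n$ with at most $\theta n$ cycles. Let $U\subset X$ be such that for each $x$ at most one of the points $\alpha^{Ne}x$, $1\leq e\leq q$, counted with multiplicity, lies in $U$. Let $\beta$ act by a fixed permutation on $U$ and by a uniformly random permutation on $X':=X\setminus U$. Then with probability at least $1-e^{-\theta n}$, every $\eps$-solution of $(\mathrm H_N)$ is $\eta$-constant.
\end{prop}
\begin{proof}
By double counting $|U|\leq n/q$, so $n':=|X'|\geq n/2$. To a pair $(f,z)$ we associate the functions $\xi,\xi':X\to k^q$ given by
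\[\xi_e(x):=\ph_e(f(\alpha^{-Ne}x)),\qquad\xi'_e(x):=\psi_e(z(\alpha^{-Ne}x)).\]
They do not depend on $\beta$. If $(f,z)$ is an $\eps$-solution, then $\xi=\xi'\circ\beta$ at all but $q\eps n$ points. Let $\nu$ and $\nu'$ be the empirical distributions of $\xi$ and $\xi'$ on $X'$.

We claim that the number of $f$ with a given $\nu$ is at most
\[\exp\left(n'\ent(\nu)/3+O(\theta n)\right).\]
By the chain rule, one of the three classes $I$ satisfies $\ent_\nu(\xi_I\mid\xi_{>I})\leq\ent(\nu)/3$, where $\xi_{>I}$ consists of the coordinates which come after $I$. By $(*)$, the value $f(x)$ is determined by the values $\xi_e(\alpha^{Ne}x)$ with $e\in I$ and $\alpha^{Ne}x\in X'$. This has two consequences. First, $f$ is determined by the restriction of $\xi_I$ to $X'$. Second, $\xi_{>I}(x)$ is determined by the values of $\xi_I$ at those of the points $\alpha^{-1}x,\ldots,\alpha^{-Nq}x$ which lie in $X'$.

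Enumerate each cycle of $\alpha$ in order, and prescribe $\xi_I$ at its first $Nq$ points (at all of them if the cycle is shorter). There are $\exp(O(\theta n))$ ways to do this. For each $f$ with the prescribed values, consider the product of the conditional probabilities $\nu(\xi_I(x)\mid\xi_{>I}(x))$ over the remaining points $x\in X'$. In each factor the condition is a function of the earlier values of $\xi_I$, so the sum of these products over $f$ is at most $1$. If $f$ has distribution $\nu$, its product is at least the product over all of $X'$, which equals $\exp(-n'\ent_\nu(\xi_I\mid\xi_{>I}))$. This proves the claim. The same bound holds for $z$ and $\nu'$.

Now fix $(f,z)$. On $X'$, the function $\xi'\circ\beta$ is uniformly distributed among the $\exp(n'\ent(\nu')-O(\log n))$ functions with distribution $\nu'$. At most $\exp(o_\eps(1)n)$ of them agree with $\xi$ outside $q\eps n$ points, where $o_\eps(1)$ tends to $0$ with $\eps$. If one does, then $|\ent(\nu)-\ent(\nu')|\leq o_\eps(1)$. There are polynomially many pairs $(\nu,\nu')$. So for $h>0$, the expected number of $\eps$-solutions with $\max(\ent(\nu),\ent(\nu'))\geq h$ is at most
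\[\exp\left(-hn/6+o_\eps(1)n+O(\theta n)+O(\log n)\right).\]
This is at most $e^{-\theta n}$ if $\eps$ and $\theta$ are small in terms of $h$ and $n$ is large.

Finally, suppose that both entropies are less than $h$. If $h$ is small enough, there are vectors $v,v'\in k^q$ such that $(\xi,\xi')=(v,v')$ outside fewer than $\eta n/q$ points of $X'$. Then for more than $(1-\eta)n$ points $x$ we have $\ph_e(f(x))=v_e$ and $\psi_e(z(x))=v'_e$ for all $e$ but at most one. For two such points, one of the three classes contains no exceptional index. So by $(*)$ the pair $(f,z)$ takes the same value at both.
\end{proof}

\subsection{Actions which are not solvable}

Put $L_N:=(q+1)N$. Let $G_N$ be the kernel of the homomorphism $G\to\bz/L_N\bz$ which sends $\alpha$ to $1$ and the other generators to $0$. It is freely generated by $\alpha^{L_N}$ and the elements $\alpha^{-l}\gamma\alpha^l$, where $0\leq l<L_N$ and $\gamma\neq\alpha$ is a generator. This basis contains the $s_{N,e}$.

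We embed $G_N$ in $\Gamma$ by sending $s_{N,e}$ to $\sigma_e$, and the rest of the basis to a free family in the subgroup generated by the two spare edges. In this way $G_N$ acts on $W_m$. The induced action of $G$ is on the set
\[Y_{N,m}:=\bigsqcup_{0\leq l<L_N}\alpha^lW_m.\]
Each $g\neq1$ has no fixed point in $Y_{N,m}$ for large $m$. Indeed, a fixed point would give one in $W_m$ for one of the finitely many conjugates $\alpha^{-l}g\alpha^l$.

\begin{prop}\label{prop:unsolv}
Every function $y:W_m\to k^q$ violates $(\mathrm I_N)$ at no fewer than $|W_m|/2q$ points of $W_m$.
\end{prop}
\begin{proof}
Let $s\in T_m$. For $w\in W_m$, let $f(w)_C$ be the restriction of $s$ to the neighbours of $(C,w)$ and put $z(w)(P):=s(P,w)$. Then $(f,z)$ is an exact solution of $(\mathrm H_N)$ with scalars extended to $\fpb$. Multiplying its equations by the $y_e(w)$ and summing, we get
\[\sum_{w\in W_m}\Big(\sum_ey_e(\sigma_e^{-1}w)\psi_e\Big)(z(w))-\sum_{w\in W_m}\Big(\sum_ey_e(w)\ph_e\Big)(f(w))=0.\]

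Let $Z$ be the set where $y$ violates $(\mathrm I_N)$. The identity expresses $\sum_w\psi_1(z(w))$ as a linear combination, with coefficients independent of $s$, of the numbers $\psi_e(z(w))$ and $\ph_e(f(w))$ with $w\in Z$. The first quantity is the sum of $s$ over a fibre, and the others are the values of $s$ at no more than $2q|Z|$ points. So $2q|Z|\geq D_m=|W_m|$ by Corollary \ref{crl:obstr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}]
Take $N=1$. Call a $G_1$-orbit in $W_m$ \textit{bad} if every $y$ violates $(\mathrm I_1)$ at a proportion at least $1/2q$ of its points. By Proposition \ref{prop:unsolv} every $W_m$ contains a bad orbit. The image in $W_{m-1}$ of a bad orbit is bad, because pulling back a function preserves the proportion of violations. So by K\H onig's lemma there is a compatible sequence of bad orbits.

Choose compatible points $w_m$ in these orbits, and let $H_m\leq G_1$ be the stabilizer of $w_m$. Then $G/H_m$ is an orbit in $Y_{1,m}$, so the profinite action $a^{(H_m)}$ is free. On $G/H_m$ every function violates $(\mathrm I_1)$ at a proportion at least $1/(2qL_1)$ of the points. Measurable functions on the profinite space are approximated by functions on the finite quotients. Hence $a^{(H_m)}$ is not $1$-solvable.

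Almost surely $\Sigma_{\rm rand}$ is a sofic approximation, and in particular $\alpha$ has $o(n)$ cycles. Condition on $\alpha$ and apply Proposition \ref{prop:random} with $U=\emptyset$ to a sequence of values of $\eta$ tending to $0$. By the Borel--Cantelli lemma, $a_\ul^{\Sigma_{\rm rand}}$ is almost surely not $1$-singular. We conclude by Corollary \ref{crl:incomp}.
\end{proof}

\subsection{Minimal classes}

\begin{proof}[Proof of Theorem \ref{thmb}]
Let $N_1<N_2<\cdots$ be the primes greater than $q$. Choose $m_n$ so that the first $n$ non-trivial elements of $G$, in a fixed enumeration, have no fixed point in $Y_{N_j,m_n}$ for $j\leq n$. Let $X_n$ be a disjoint union of copies of these $n$ actions such that $|X_n|\geq2^n$ and the copies of the $j$-th one fill a proportion at least $2^{-j}$ of $X_n$.

Fix $S\subset\bn=\{1,2,\ldots\}$. Let $U_n\subset X_n$ be the union of the sets $\alpha^{N_je}W_{m_n}$, $1\leq e\leq q$, taken in all the copies of $Y_{N_j,m_n}$ with $j\in S$. It is $\beta$-invariant and contains at most half of $X_n$. We replace $\beta$ on $X_n\setminus U_n$ by a uniformly random permutation and leave everything else unchanged. We claim that almost surely the resulting sequence $\Sigma_S$ has the following three properties.

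\textit{It is a sofic approximation.} Let $g$ be a reduced word of length $\ell$, and let $n$ be so large that no non-trivial subword of $g$ has a fixed point in the original action. Follow $g$ from a point $x$, revealing the random edges as they are needed. The far end of a new edge is uniform among at least $|X_n|/2-\ell$ points. So with probability $1-O_\ell(1/|X_n|)$, each such end is at distance greater than $\ell$ from all the points visited earlier, in the original Schreier graph of the letters of $g$. Between two random edges the path follows the original action. On this event it therefore never visits a point twice. So the expected proportions of fixed points of $g$ are summable in $n$.

\textit{If $j\in S$, its ultraproduct is not $N_j$-solvable.} In a copy of $Y_{N_j,m_n}$, the action of $s_{N_j,e}$ on $W_{m_n}$ only uses $\beta$ on $U_n$, so it has not changed. By Proposition \ref{prop:unsolv}, every function violates $(\mathrm I_{N_j})$ at a proportion at least $2^{-j}/(2qL_{N_j})$ of $X_n$, for $n\geq j$.

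\textit{If $j\notin S$, its ultraproduct is not $N_j$-singular.} Let $x\in\alpha^lW_{m_n}$ be a point in a copy of $Y_{N_i,m_n}$ with $i\in S$. If $\alpha^{N_je}x\in U_n$, then $l+N_je\equiv0\pmod{N_i}$. Since $N_i$ and $N_j$ are distinct primes greater than $q$, this holds for at most one $e$. So Proposition \ref{prop:random} applies, and the Borel--Cantelli lemma completes the proof of the claim.

For each $S$ we fix a realization with these properties. If $j\in S\setminus S'$, then Corollary \ref{crl:incomp} applies to the ultraproducts of $\Sigma_S$ and $\Sigma_{S'}$ with $N=N_j$. This proves the first assertion.

For the second, recall from \cite{AE} and \cite[\S2]{Ca} that the weak equivalence classes form a compact metrizable space. In this space $\prec$ is closed, and the $\ul$-limit of a sequence is the class of its ultraproduct. The free classes are those above the Bernoulli shift \cite{AW}, so they form a closed set. The classes of the actions $a^\Sigma_\ul$ are exactly the free classes in the closure of the finite actions, so they form a compact set.

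In this set every chain has a lower bound, by the finite intersection property. By Zorn's lemma there is a minimal element below each $a_\ul^{\Sigma_S}$. These minimal elements are pairwise distinct by the first assertion.
\end{proof}

\section{Regular graphs}

In this section we prove Theorem \ref{thmc}. An equation can no longer refer to labels of the edges, so the coefficients of the code have to be built into the graph itself.

\subsection{Random graphs}

We will use two results of \cite{BS}. First, every infinite set of admissible sizes has a subsequence along which independent random $d$-regular graphs converge locally-globally, almost surely, to a fixed limit. Second, if $x_0$ is the value of a typical process at a vertex and $x_1,\ldots,x_d$ are its values at the neighbours, then
\[\ent(x_0,x_1,\ldots,x_d)\geq\tfrac d2\,\ent(x_0,x_1).\]

Let $d\geq3$ and let $p$ be an odd prime. We call an $\fp$-valued process \textit{biased harmonic} if $\Delta x=0$ almost surely and $1/p<\mathbf P(x_0=0)<1$.

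\begin{lem}\label{lem:atyp}
A biased harmonic process is not typical.
\end{lem}
\begin{proof}
Since $x_d$ is determined by $x_0,\ldots,x_{d-1}$, we have
\[\ent(x_0,\ldots,x_d)\leq\ent(x_0)+(d-1)\ent(x_1\mid x_0)=\tfrac d2\ent(x_0,x_1)-\left(\tfrac d2-1\right)I(x_0;x_1),\]
where $I$ is the mutual information. If the process is typical, then $I(x_0;x_1)=0$ and the inequality is an equality. So $x_0,\ldots,x_{d-1}$ are independent. As $x_d=dx_0-x_1-\cdots-x_{d-1}$ has the same law as $x_1$, we get $\ent(x_1+x_2)=\ent(x_1)$. Thus $x_1+x_2$ is independent of $x_2$, and the law of $x_1$ is invariant under translation by the differences of points of its support. It is therefore uniform or a point mass, and in neither case is the process biased.
\end{proof}

\begin{lem}\label{lem:altgraph}
Consider a large girth sequence, and write $n$ for the number of vertices of one of its graphs. If the nullity of $\Delta$ over $\fp$ is $o(n)$, then $\Delta x=1$ can be solved at all but $o(n)$ vertices. Otherwise a subsequence models a biased harmonic process.
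\end{lem}
\begin{proof}
The first assertion is proved as in Proposition \ref{prop:alt}. Suppose that the nullity is at least $\delta n$, with $n$ large. Then there are disjoint sets of vertices $V_0,V_1$ of size at least $\delta n/3$ such that the kernel projects onto $\fp^{V_0\cup V_1}$. Let $z$ be a uniformly random element of the kernel among those vanishing on $V_0$.

The restriction of $z$ to $V_1$ is uniform, so with probability tending to $1$ the support of $z$ has at least $\delta n/6$ elements. Each coordinate of $z$ is uniform or zero, so the expected size of the support is at most $(1-1/p)(1-\delta/3)n$. By Markov's inequality, the size is at most $(1-1/p)(1-\delta/6)n$ with probability at least $\delta/6$. We choose $z$ satisfying both bounds and pass to a local limit.
\end{proof}

\subsection{Graphs with no approximate solution}

Let $d$ be large and let $c$ be the constant of Theorem \ref{thm:tower}. By the prime number theorem in progressions, there is a prime $p\equiv3\pmod4$ which does not divide $d$ and satisfies $3cp^2\leq d\leq12cp^2$. We take the tower associated with $p$. Observe that $2\kappa+3\leq d$.

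\begin{lem}\label{lem:tree}
There are a tree $\tau$ with at most $2p^{4/5}+2$ vertices and labels $\xi_v\in\fp^\times$ on its vertices such that $\sum_{w\sim v}\xi_w=d\xi_v$ for every $v$, and $\sum_v\xi_v\neq0$.
\end{lem}
\begin{proof}
Weil's bound for Kloosterman sums implies that a hyperbola $ab=\theta$, with $\theta\in\fp^\times$, has $J^2/p+O(\sqrt p\log^2p)$ points in any box of side $J<p$; see \cite{Sh}. So there are integers $1\leq j_1,j_2\leq p^{4/5}$ such that, in $\fp$, the element $a:=d^2-j_1$ satisfies $a(d^2-j_2)=d^2$ and $a\neq-d$.

Take two adjacent vertices with labels $d$ and $a$. Attach $j_1$ leaves with label $1$ to the first, and $j_2$ leaves with label $a/d$ to the second. The equations hold at all the vertices, and the sum of the labels is $d(d+a)\neq0$.
\end{proof}

We give each vertex $v$ of $\tau$ exactly $d-\deg v$ \textit{free half-edges}, labelled $\xi_v$. Their total number $\sigma$ is $O(p^{14/5})$, so $3\sigma\leq t$. The sum of their labels is $d\sum_v\xi_v-\sum_v\sum_{w\sim v}\xi_w=0$.

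Divide the neighbours of each curve $C$ of $\cg_0$ into \textit{blocks} of sizes between $\kappa+2$ and $2\kappa+3$. Each point lies in $t$ blocks, which belong to distinct curves. By Theorem \ref{thm:tower}(1), the value of $r\in R_C$ at a point of a block $B$ is a linear function of its values at the other points of $B$. A generic combination of these identities gives coefficients $c_{B,P}\in\fpb^\times$ with
\begin{equation}\label{eq:block}
\sum_{P\in B}c_{B,P}\,r(P)=0\quad\text{for every }r\in R_C.
\end{equation}
Let $k$ be a finite field containing all of them. For $\lambda\in k^\times$, we denote by $\lambda\tau$ the tree $\tau$ with all the labels multiplied by $\lambda$.

We view multisets of labels as elements of the free abelian group $\bz[k^\times]$. We write $\mathbf 1$ for the multiset containing each label once, and $h$ for the multiset of labels of the free half-edges of $\tau$. A \textit{relation} is a multiset of two or three labels with sum $0$ in $k$.

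\begin{lem}\label{lem:rel}
There is a finite family $\mathcal R$ of relations whose sum is $h+u\sigma\mathbf 1$, for some integer $u\geq0$.
\end{lem}
\begin{proof}
Modulo the relations, every element of $\bz[k^\times]$ reduces to $0$ or to a single label. So the relations generate the kernel of $\bz[k^\times]\to k$, and this kernel contains $h$. Write $h$ as an integer combination of relations. The multiples of a relation by all the $\lambda\in k^\times$ add up to $2\cdot\mathbf 1$ or $3\cdot\mathbf 1$. By adding such sums we can first make all the coefficients non-negative, and then make the coefficient of $\mathbf 1$ divisible by $\sigma$.
\end{proof}

\begin{prop}\label{prop:graphs}
There are $\eps>0$ and $d$-regular graphs of arbitrarily large girth on which every $\fp$-valued function $x$ has $\Delta x\neq1$ at a proportion at least $\eps$ of the vertices.
\end{prop}
\begin{proof}
We build a finite graph $Y$ over $\cg_0$, lift it along the tower, and complete the lifts to regular graphs.

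\textit{Clusters.} Fix a point $P_0\in\cp_0$ and a large integer $K$. Over each point $P\neq P_0$ we put $Kt$ copies of $\lambda\tau$ for every $\lambda\in k^\times$. Over $P_0$ we put $Kt+u$ copies of every $\lambda\tau$, and \textit{one extra copy} of $\tau$. The vertices of these copies are the \textit{tree vertices}. All the vertices added from now on are \textit{ground vertices}.

For each relation in $\mathcal R$, we add a ground vertex over $P_0$ and attach to it free half-edges over $P_0$ carrying the labels of the relation. Since $K$ is large, we can do this without using any copy of the tree twice. We call the connected components obtained so far \textit{clusters}. Each cluster is a tree with at most $3\sigma\leq t$ free half-edges. By Lemma \ref{lem:rel}, over every point there remain exactly $K\sigma t$ free half-edges with each label.

\textit{Blocks.} Over a point $P$, split the free half-edges with a given label into $K\sigma$ groups of size $t$. The half-edges are then the edges of a bipartite multigraph between clusters and groups, of maximum degree $t$. By K\H onig's theorem we can colour them properly, using as colours the $t$ blocks through $P$. The half-edges of a cluster get distinct colours, and exactly $K\sigma$ half-edges over $P$ have a given colour and a given label.

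For each block $B$ and each $\lambda\in k^\times$, we add $K\sigma$ ground vertices over the curve of $B$. To each of them we attach, for every $P\in B$, one half-edge over $P$ with colour $B$ and label $\lambda c_{B,P}$, using every half-edge exactly once. In the resulting graph $Y$, tree vertices have degree $d$ and ground vertices have degree at most $d$.

\textit{Lifts.} Let $Y_m\to Y$ be the covering of degree $D_m$ pulled back from $\cg_m\to\cg_0$. It has one copy of each cluster over every point of the corresponding fibre. Once the clusters are contracted, the map $Y_m\to\cg_m$ is locally injective. Indeed, the edges leaving a cluster go to distinct curves, and the edges at a vertex over a curve go to distinct points. Clusters are trees, so the girth of $Y_m$ is at least the girth $g_m$ of $\cg_m$.

Let $r$ be the sum of $d-\deg v$ over the ground vertices of $Y_m$. Take a finite $r$-regular graph of girth at least $g_m$ \cite{ES}. Replace each of its vertices by a copy of $Y_m$, and attach its edges to the ground vertices so that all the degrees become $d$. The resulting $d$-regular graph has girth at least $g_m$.

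\textit{The obstruction.} Fix one copy of $Y_m$. For $s\in T_m$ define a function $z$ on the whole graph as follows. At a tree vertex of this copy, with label $\zeta$ and lying over $Q\in\cp_m$, put $z:=\zeta s(Q)$. At all the other vertices put $z:=0$.

Then $\Delta z=0$. At the tree vertices this is Lemma \ref{lem:tree}. At the ground vertices it follows from the definition of a relation and from \eqref{eq:block}. Since $\sum_{\lambda\in k^\times}\lambda=0$, only the extra copy of $\tau$ contributes to the sum of $z$, and
\[\sum_vz(v)=\Big(\sum_{v\in\tau}\xi_v\Big)\sum_{Q\in F}s(Q),\]
where $F$ is the fibre over $P_0$. The first factor is not zero.

Let $x$ be any $\fp$-valued function. As $\Delta$ is symmetric, we have $\sum_vz(v)\Delta x(v)=0$, hence
\[\sum_vz(v)=\sum_{v:\,\Delta x(v)\neq1}(1-\Delta x(v))\,z(v).\]
This holds for every $s\in T_m$. By Corollary \ref{crl:obstr}, the equation $\Delta x=1$ fails at no fewer than $D_m$ of the $D_m|Y|$ vertices of the copy. The copy was arbitrary, so we can take $\eps=1/|Y|$.
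\end{proof}

\begin{proof}[Proof of Theorem \ref{thmc}]
Part (2) is Proposition \ref{prop:graphs}. For (1), by Lemma \ref{lem:altgraph} it is enough to see that the nullity of $\Delta$ on the random graph is $o(n)$ in probability. Much more precise information is in \cite{Me}, but here is a short argument. Suppose that for infinitely many $n$ the nullity is at least $\delta n$ with probability at least $\delta$. Pass to a subsequence of these sizes along which the random graphs converge almost surely to a fixed limit. By independence, infinitely many of them have nullity at least $\delta n$. So Lemma \ref{lem:altgraph} gives a typical biased harmonic process, which contradicts Lemma \ref{lem:atyp}.

Along a sufficiently sparse convergent subsequence, the approximate solutions in (1) give a typical process with $\Delta x=1$. By (2), no process with $\Delta x=1$ is universal.

Finally, a locally-globally convergent sequence models every process modelled by one of its subsequences. So by Lemma \ref{lem:altgraph} it models either a process with $\Delta x=1$ or a biased harmonic process. Neither is universal, by (2) and Lemma \ref{lem:atyp}.
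\end{proof}

\section{Sofic entropy}

As in \cite[\S3.2]{Ca}, we define $\heb_\Sigma$ using the limit along $\ul$. The domain $\dom(\Sigma)$ is the class of pmp actions $b$ on standard probability spaces with $\heb_\Sigma(b)>-\infty$, that is $\heb_\Sigma(b)\geq0$. We use two results of \cite{Ca}. An action $b$ lies in $\dom(\Sigma)$ if and only if $b\prec a^\Sigma_\ul$. Every pmp action on a diffuse space is weakly equivalent to an action on a standard space.

\begin{proof}[Proof of Corollary \ref{crld}]
For each $\Sigma$, choose a standard action $b_\Sigma$ weakly equivalent to $a^\Sigma_\ul$. Then $b_\Sigma\in\dom(\Sigma')$ if and only if $a^\Sigma_\ul\prec a^{\Sigma'}_\ul$, and this is equivalent to $\dom(\Sigma)\subset\dom(\Sigma')$. So the domains are ordered in the same way as the classes of the ultraproducts, and Theorem \ref{thmb} gives the second assertion.

The ultraproduct of the finite actions $G/H_n$ is weakly equivalent to the profinite action $a^{(H_n)}$ \cite[\S2.4]{Ca}. By Theorem \ref{thma}, the action $b_{\Sigma_{\rm rand}}$ is almost surely not weakly contained in it. So its entropy is non-negative along $\Sigma_{\rm rand}$ and equal to $-\infty$ along the chain.
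\end{proof}

\end{document}
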